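\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\cc}{\subset\subset}

\title[Approximately injective deformations]{Approximately injective deformations in three dimensions are strong limits of homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

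\begin{document}
\begin{abstract}
We prove that an orientation preserving deformation of class $W^{1,p}$, $3\le p<\infty$, of a three-dimensional body is a strong $W^{1,p}$-limit of homeomorphisms as soon as it is a locally uniform limit of injective continuous maps. No regularity and no energy bound is required of the latter.
With prescribed boundary values, the limits of Sobolev homeomorphisms are thus characterized by the shape of their fibers.
For energies of $p$-growth, this identifies the constraint produced by a vanishing self-repulsion term which enforces injectivity everywhere.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

A deformation of an elastic solid should be injective, but injectivity can be lost along minimizing sequences. Variational models therefore work with a closed substitute, and three such substitutes are in use.
The Ciarlet--Ne\v{c}as condition \cite{CiaNe} asks for injectivity almost everywhere.
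Approximate injectivity \cite{Kroe} asks that the deformation be a uniform limit of injective continuous maps.
The most restrictive choice is the closure of the injective deformations in the Sobolev space $W^{1,p}$. This is the class which can be reached, with convergence of the strains, by a penalization or a numerical scheme that keeps all its approximations injective.

Kr\"omer and Reiter \cite{KroeRei} showed that these conditions agree for deformations whose distortion is so well controlled that they are open and discrete, and they left the general case open.
Almi, Kr\"omer and Molchanova \cite{AKM} then exhibited deformations which satisfy the Ciarlet--Ne\v{c}as condition although two parts of the body cross each other, and asked when a deformation can be obtained as a limit of Sobolev homeomorphisms.
In the plane, such limits have been characterized by Iwaniec and Onninen \cite{IO} and by De~Philippis and Pratelli \cite{DP}. The three-dimensional problem is recorded as open in \cite{BCHK}.

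In this article, we show that in three dimensions the only obstruction is topological: for $p\ge3$, every approximately injective, orientation preserving map in $W^{1,p}$ is a strong limit of Sobolev homeomorphisms (Theorem~\ref{thm:main}). No integrability of the distortion is assumed, so the map may collapse a dense family of continua.
Boundary values can be preserved, and the condition then says that all fibers are cellular (Theorem~\ref{thm:dirichlet}). For orientation preserving maps, this is the spatial counterpart of the theorem of Iwaniec and Onninen. The consequence for vanishing self-repulsion is given in Corollary~\ref{cor:gamma}.

The question is related to the Ball--Evans problem of approximating a given Sobolev \emph{homeomorphism} by diffeomorphisms. That problem was solved in the plane in \cite{IKO,HP}, and in three dimensions in recent preprints, see \cite{OAI} for $p>2$. Here, no Sobolev homeomorphism is given, and the task is to produce one. Our two theorems do not use \cite{OAI}, and we have not compared the methods. It only enters in Corollary~\ref{cor:gamma}, to obtain strong convergence of smooth maps.

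The difficulty is that the injective maps provided by the hypothesis can have arbitrarily large energy. We use only one of them, and only its topology. It pulls back the coordinate planes to three families of surfaces, whose intersections with the edges of a fine mesh are counted by the gradient of the limit. We simplify these surfaces as in the normal surface theory of Kneser and Haken (see \cite{Hat}), and we remove superfluous double curves by Dehn's exchange of discs. As in the work of Meeks and Yau \cite{MY}, the exchange creates no new area. Superfluous triple points cannot be removed in this way, so we prevent them in advance with the help of the Monge--Amp\`ere equation. We also need a Sobolev version of the immersion technique of Edwards and Kirby \cite{EK} and Sullivan \cite{Sul}.

Our approximation does not control negative powers of the Jacobian, see Remark~\ref{rem:limits}.

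\subsection*{General assumptions}

Throughout, $\Omega\subset\R^3$ is a bounded Lipschitz domain and $3\le p<\infty$. Constants $c,C>0$ depend at most on $p$, unless indicated otherwise. Matrices carry the operator norm, and $B_R=B(0,R)$.

A map $y\in W^{1,p}(\Omega;\R^3)$ has \emph{finite distortion} if at almost every point, either $\det\nabla y>0$ or $\nabla y=0$. This includes the class $W^{1,p}_+$ of maps with $\det\nabla y>0$ a.e. Such maps have a continuous representative which is differentiable a.e.\ and satisfies $\abs{y(E)}\le\int_E\det\nabla y$ for measurable sets $E$, see \cite[Chapters 2 and 4]{HK}. A point is \emph{regular} if $y$ is differentiable there with positive Jacobian.

We call $y$ \emph{approximately injective} if on every open set $V\cc\Omega$, it is a uniform limit of injective continuous maps.
For a bounded open set $V\subset\R^3$, we let $\Acal(V)$ denote the class of bounded maps in $W^{1,p}(V;\R^3)$ which have finite distortion and are uniform limits of injective continuous maps on $V$.

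\section{Preliminary results}\label{sec:pre}

We use two classical facts from three-dimensional topology.
\begin{itemize}
\item[(T1)] An injective continuous map from an open subset of $\R^3$ to $\R^3$ is a uniform limit of smooth embeddings. If it is a smooth embedding near a compact set, it can be left unchanged on that set \cite{Moi,Ham,Mun}.
\item[(T2)] A smooth $2$-sphere in $\R^3$ bounds a smooth ball (Alexander's theorem, see \cite{Hat}), and a diffeomorphism between the boundaries of two smooth balls extends to the balls \cite{Sma}.
\end{itemize}

\begin{lemma}\label{lem:regular}
If $x$ is a regular point of $y\in\Acal(V)$, then $y^{-1}(y(x))=\{x\}$.
\end{lemma}

\begin{proof}
On every sufficiently small ball $B$ centered at $x$, the map $y$ has degree one at $y(x)$. Hence $h(B)$ contains a fixed neighborhood of $y(x)$ for all continuous $h$ close to $y$. If $h$ is injective, $h(V\setminus B)$ misses this neighborhood, and so does $y(V\setminus B)$ in the limit.
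\end{proof}

The next lemma joins a map to the identity without destroying injectivity. Let $K$ be the closure of an open set with smooth compact boundary, and put $d=\dist(\cdot,K)$. Let $\eta>0$ be such that $d$ is smooth with $\abs{\nabla^2d}\le1/d$ on $\{0<d<2\eta\}$. This holds for small $\eta$, and for all $\eta$ if $K$ is a ball. We write $S=\{\dist(\cdot,\partial K)<2\eta\}$.

\begin{lemma}[cut-off]\label{lem:cutoff}
There is an absolute constant $c_0>0$ such that to every continuous $F:S\to\R^3$ with $\sup\abs{F-\id}<c_0\eta$, one can assign a continuous map $F^\flat:K\cup S\to\R^3$, continuously with respect to uniform convergence, with the following properties.
\begin{enumerate}
\item[(i)] $F^\flat=\id$ on $K$, $F^\flat=F$ on $\{d\ge\eta\}$, and $\abs{F^\flat-\id}\le\eta$.
\item[(ii)] If $F\in W^{1,p}$ has finite distortion, the same holds for $F^\flat$, and
\[ \int_{S\setminus K}\abs{\nabla F^\flat}^p\le C\int_S\abs{\nabla F}^p . \]
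\item[(iii)] If $F$ is a smooth embedding, there are injective continuous maps $F_j$, equal to $F^\flat$ outside $\{0<d<\eta\}$, with $F_j-F^\flat\to0$ uniformly and in $W^{1,p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Periodic immersions.}
Let $T=\R^3/\Z^3$, let $M\subsetneq T$ be open and connected, and let $Y$ be $\R^3$ or $T$. By the immersion theorem for open manifolds \cite{Hir,Phi}, the assignment $f\mapsto(f,\nabla f)$ is a bijection from regular homotopy classes of immersions $M\to Y$ to homotopy classes of maps $M\to Y\times GL_3(\R)$.

Hence there is a $\Z^3$-periodic immersion $\theta:\R^3\setminus\Z^3\to\R^3$ whose derivative is homotopic to the constant $I$ on $T\setminus\{0\}$. On $\R^3\setminus\frac12\Z^3$, there is a periodic regular homotopy $\theta_t$, $0\le t\le1$, from $\theta$ to $\theta(2\,\cdot)$. Multiplying by a large constant, we may assume that the singular values of $\nabla\theta$ and $\nabla\theta_t$ are at least $2$ at distance $\ge10^{-3}$ from the respective punctures. On $\{\dist(\cdot,\Z^3)>10^{-3}\}/\Z^3$, the maps $x$ and $x+\theta(x)$ are then regularly homotopic immersions into $T$. Lifting the homotopy and correcting it by a path of translations, we can write it as $x+\Theta(t,x)$, $-1\le t\le0$, with $\Theta$ periodic in $x$, $\Theta(-1,\cdot)=0$ and $\Theta(0,\cdot)=\theta$. We take all homotopies smooth and stationary near their ends, and we put
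\[ \Theta(t,x)=0\quad(t\le-1),\qquad \Theta(t,x)=\theta_{t-k}(2^kx)\quad(k\le t\le k+1,\ k=0,1,\dots). \]
If $k=\lfloor t\rfloor\ge-1$ and $\dist(x,2^{-k-1}\Z^3)\ge2^{-k}10^{-3}$, then
\begin{equation}\label{eq:Theta}
 \abs{\partial_t^i\nabla_x^j\Theta}\le C2^{jt}\quad(i+j\le2),\qquad \abs{(I+\nabla_x\Theta)^{-1}}\le C2^{-t}.
\end{equation}

\emph{An immersion of the shell.}
Let $L$ be a large absolute constant. By scaling, we may assume that $\eta=16L$. On $S\setminus K$, define
\[ t(x)=\log_2\frac{L}{d(x)},\qquad \ell(x)=\min\{1,2^{-t(x)}\},\qquad \iota(x)=x+\Theta(t(x),x). \]
Call $a$ a \emph{puncture} if $k=\lfloor t(a)\rfloor\ge-2$ and $a\in2^{-k-2}\Z^3$, and put $r_a=2^{-k}/100$. Notice that $\abs{\nabla t}\le2^{t+1}/L$ and $\abs{\nabla^2t}\le C4^t$. For large $L$, the balls $B(a,3r_a)$ are therefore disjoint, and \eqref{eq:Theta} applies outside the balls $B(a,r_a/2)$ wherever $t\ge-1$. Outside these balls, we obtain
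\[ \abs{\iota-\id}\le L/2,\quad \abs{\nabla\iota}\le C/\ell,\quad \abs{(\nabla\iota)^{-1}}\le C\ell,\quad \abs{\nabla^2\iota}\le C/\ell^2, \]
and $\iota=\id$ on $\{d\ge2L\}$. Thus, for $x\notin\bigcup_aB(a,r_a)$, the restriction $\iota_x$ of $\iota$ to $B(x,c\ell(x))$ is a diffeomorphism whose image contains a ball of absolute radius around $\iota(x)$. For small $c_0$, we can define
\[ F^*(x)=\iota_x^{-1}\big(F(\iota(x))\big),\qquad\text{and}\qquad \abs{F^*(x)-x}\le Cc_0\eta\,\ell(x). \]
Let $\omega$ be the $3$-Lipschitz map which sends each $B(a,2r_a)$ to $a$, stretches the annulus $B(a,3r_a)\setminus B(a,2r_a)$ radially onto $B(a,3r_a)$, and is the identity elsewhere. Put $F^\flat=\id$ on $K$, $F^\flat=a$ on $B(a,r_a)$, and $F^\flat=\omega\circ F^*$ otherwise. For small $c_0$, we have $\abs{F^\flat-\id}\le\ell\le d/L$ on $\{0<d<8L\}$, and $F^\flat=F$ on $\{d\ge8L\}$. So $F^\flat$ is continuous, depends continuously on $F$, and satisfies (i).

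\emph{Proof of} (ii).
Outside $K$, the map $F^\flat$ is locally constant or of the form $\omega\circ\iota_x^{-1}\circ F\circ\iota_x$, so it has finite distortion. For $0<d(x)<\eta$, a change of variables gives
\[ \ell(x)^{-3}\int_{B(x,c\ell(x))}\abs{\nabla F^\flat}^p\le C\int_{B(x,L)}\abs{\nabla F}^p . \]
Integration in $x$ yields the estimate. As $F^\flat-\id$ is continuous and vanishes on $K$, it is of class $W^{1,p}$ across $\partial K$.

\emph{Proof of} (iii).
If $F^*(x)=F^*(x')$, then $x'\in B(x,c\ell(x))$ and $F(\iota(x))=F(\iota(x'))$, whence $x=x'$. So $F^*$ is a smooth embedding, and it avoids $K$. The sphere $F^*(\partial B(a,r_a))$ bounds a ball in $B(a,2r_a)$. The interior of this ball misses the image of $F^*$, because the image of the open annulus $r_a<\abs{x-a}<3r_a$ is connected, avoids the sphere and has points outside the ball. By (T2), $F^*$ extends to an embedding across all balls $B(a,r_a)$. Now replace $\omega$ on $B(a,3r_a)$ by the homeomorphism $(1-\delta_a)\omega+\delta_a\id$, and let the numbers $\delta_a>0$ tend to zero sufficiently fast.
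\end{proof}

Let $K$ be a ball with $K\cup S\cc V$, and let $A$ be an orientation preserving affine map such that Lemma~\ref{lem:cutoff} applies to $A^{-1}\circ y$. We \emph{flatten} $y$ on $K$ by replacing it with $A\circ(A^{-1}\circ y)^\flat$ on $K\cup S$. If $y$ is a smooth embedding, the approximations from (iii) are injective on all of $V$, since by the Jordan--Brouwer theorem they map the ball $\{d\le\eta\}$ onto the same set as $y$. By (T1) and the continuity of $F\mapsto F^\flat$, flattening therefore preserves $\Acal(V)$.

\begin{lemma}\label{lem:affine}
Let $y\in\Acal(V)$.
\begin{enumerate}
\item[(i)] Suppose that $y$ is affine with positive Jacobian on each of finitely many disjoint open balls. Then $y$ is a uniform limit of smooth embeddings which agree with $y$ on given compact subsets of these balls.
\item[(ii)] Let $U\subset V$ be open and $\eps>0$. There are $y'\in\Acal(V)$, equal to $y$ outside a compact subset of $U$, and a finite union $G$ of open balls with disjoint closures in $U$, such that $y'$ is affine with positive Jacobian on each ball and
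\[ \norm{y'-y}_{\infty}+\int_U\abs{\nabla y'-\nabla y}^p+\int_{U\setminus G}\abs{\nabla y'}^p<\eps . \]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take slightly smaller balls and a small $\eta$, flatten a smooth embedding which is sufficiently close to $y$, and apply Lemma~\ref{lem:cutoff}(iii) and (T1).

For (ii), let $x\in U$ be a regular point which is an $L^p$-Lebesgue point of $\nabla y$, and fix $\gamma\in(0,1)$. For small $r$, we can flatten $y$ on $K=\overline B(x,r)$, with $\eta=\gamma r$ and with $A$ the Taylor polynomial of $y$ at $x$. With $B=K\cup S$, the resulting map satisfies
\[ \limsup_{r\to0}\frac1{\abs B}\Big(\int_B\abs{\nabla y'-\nabla y}^p+\int_{B\setminus K}\abs{\nabla y'}^p\Big)\le C(x)\gamma . \]
Choose $\gamma=\gamma(x)$ to make the right-hand side less than $\eps/(4\abs U)$. By Vitali's theorem, finitely many disjoint small balls $B$ of this kind cover the regular points of $U$ up to a set of arbitrarily small measure. Since $\nabla y=0$ at almost every other point, flattening in these balls proves the claim.
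\end{proof}

\section{Approximation by homeomorphisms}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, $3\le p<\infty$, and suppose that $y\in W^{1,p}(\Omega;\R^3)$ has finite distortion. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $y$ is approximately injective.
\item[(ii)] $y$ is a weak $W^{1,p}$-limit of smooth embeddings of $\overline\Omega$.
\item[(iii)] $y$ is a strong $W^{1,p}$-limit of injective maps in $W^{1,p}(\Omega;\R^3)\cap C(\overline\Omega;\R^3)$.
\end{enumerate}
\end{theorem}

The main part of the proof is the following estimate. It is essential that its constant depends only on $p$.

\begin{proposition}\label{prop:bound}
Let $\Omega\cc V$, $y\in\Acal(V)$, $0\le\varphi\in C_c(V)$ and $\eps>0$. Then there is a smooth embedding $h$ of $\overline\Omega$ with $\abs{h-y}\le\eps$ and
\[ \int_\Omega\varphi\abs{\nabla h}^p\le C\int_V\varphi\abs{\nabla y}^p+\eps . \]
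\end{proposition}

We prepare its proof in the next three subsections.

\subsection{Moving the singular values away from a lattice}\label{ssec:cores}

A set of small measure may be almost dense. Still, a diffeomorphism with an absolute Lipschitz bound can move it a definite relative distance away from a fine lattice.

\begin{lemma}\label{lem:lattice}
There is an absolute constant $c_1\in(0,\frac1{10})$ with the following property. Given $R>0$ and $\delta\in(0,R/2)$, let $E\subset B_R$ be a compact set of sufficiently small measure. Then for all sufficiently small $\lambda>0$, there is a diffeomorphism $\pi$ of $\R^3$ with $\abs{\nabla\pi}\le C$ and $\abs{\pi-\id}\le\delta$ such that for every $\zeta\in\lambda\Z^3\cap B_{2R}$, the ball $B(\zeta,c_1\lambda)$ misses $\pi(E)$ and $\pi^{-1}$ is a translation on it.
\end{lemma}

\begin{proof}
Choose an open set $O$ with $E\subset O\cc B_R$ and a smooth function $f>0$ on $\overline B_{4R}$ such that $f\ge2$ on $O$ and $\int f$ is small. By \cite{CNS}, the problem
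\[ \det\nabla^2w=f\ \text{ in }B_{4R},\qquad w=0\ \text{ on }\partial B_{4R} \]
has a uniformly convex solution $w\in C^\infty(\overline B_{4R})$. Aleksandrov's maximum principle \cite[Section 1.4]{Gut} gives $\abs w\le CR(\int f)^{1/3}$. So we may assume that $-\delta^2/8\le w\le0$. For $z\in B_{3R}$, put
\[ v(z)=\max_{\abs a\le R}\Big(w(z+a)-\frac{\abs a^2}2\Big). \]
As a supremum of translates of $w$, the function $v$ is uniformly convex. A maximizer $a$ satisfies $\abs a\le\delta/2$, so it is an interior maximum and $0\le\nabla^2w(z+a)\le I$. Hence $f(z+a)\le1$ and $z+a\notin O$. Moreover, $z'\mapsto w(z+a)-\abs{z+a-z'}^2/2$ touches $v$ from below at $z$. Wherever $v$ is differentiable, we thus have $\nabla v(z)=a$ and
\begin{equation}\label{eq:avoid}
 \abs{\nabla v(z)}\le\delta/2,\qquad z+\nabla v(z)\notin O .
\end{equation}

Let $l_i$ be the tangent affine functions of $v$ at finitely many such points $z_i$, with slopes $a_i$. Put $\tilde v=\max_il_i$ on $\R^3$, and consider the convex cells $P_i=\{\tilde v=l_i\}$. If the $z_i$ are dense enough, $v-\tilde v$ is as small as we like on $B_{2R}$. By uniform convexity, $P_i\cap B_{2R}$ is then within distance $\frac12\dist(E,\partial O)$ of $z_i$. Together with \eqref{eq:avoid} and $E\subset B_R$, this gives
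\begin{equation}\label{eq:cells}
 (P_i+a_i)\cap E=\emptyset\quad\text{for all }i .
\end{equation}
The argument tolerates adding small constants to the $l_i$. If five of the $l_i$ agree at a point, their constant terms satisfy a nontrivial linear relation determined by the slopes. So we can arrange that no point lies in more than four cells. By compactness, for small $\lambda$, each ball $B(\zeta,\lambda/4)$ with $\zeta\in B_{2R}$ meets at most four cells. One of them fills at least a quarter of this ball, and by convexity the intersection contains a ball $B(\zeta',2c_1\lambda)$ with an absolute constant $c_1$.

Let $v^*$ be the mollification of $\tilde v$ with radius $c_1\lambda$. As $v^*$ is convex, $\pi_1=(\id+\nabla v^*)^{-1}$ is a $1$-Lipschitz diffeomorphism of $\R^3$, and $\abs{\pi_1-\id}\le\delta/2$. On $B(\zeta',c_1\lambda)$, its inverse is the translation by the corresponding $a_i$, so this ball misses $\pi_1(E)$ by \eqref{eq:cells}. Finally, compose $\pi_1$ with a $C$-Lipschitz diffeomorphism which is supported in the balls $B(\zeta,\lambda/2)$, $\zeta\in\lambda\Z^3\cap B_{2R}$, and translates each $B(\zeta',c_1\lambda)$ to $B(\zeta,c_1\lambda)$.
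\end{proof}

\begin{lemma}\label{lem:straight}
If $A\in\R^{3\times3}$, $\abs A\le1$ and $\det A>0$, there is a diffeomorphism $\Phi$ of $\R^3$ with $\abs{\nabla\Phi}\le C$, $\Phi=A$ outside $A^{-1}B_1$ and $\Phi=\id$ on $B_{1/4}$.
\end{lemma}

\begin{proof}
If $\Phi$ and $\Phi'$ work for $A$ and $A'$, then $\Phi\circ\Phi'$ works for $AA'$. By the singular value decomposition, it suffices to treat rotations and the matrices $\diag(1,1,\mu)$, $0<\mu\le1$. For a rotation, take $\Phi(x)=A_{\abs x}x$ with a suitable path of rotations $A_r$. In the second case, write $x=(x',x_3)$ and take
\[ \Phi(x)=\big(x',(1-\chi(x'))\mu x_3+\chi(x')\sigma(x_3)\big). \]
Here, $\chi$ is a fixed cut-off function equal to $1$ for $\abs{x'}\le\frac14$ and to $0$ for $\abs{x'}\ge\frac12$. The function $\sigma$ is smooth with $0<\sigma'\le2$, $\sigma(t)=t$ for $\abs t\le\frac14$ and $\sigma(t)=\mu t$ for $\abs{\mu t}\ge\frac12$. The gradient bound follows from $\abs{\sigma(t)-\mu t}\le\frac12$.
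\end{proof}

From now on, $b=c_1/50$. We say that $g\in\Acal(U)$ is \emph{prepared} if for every $\zeta\in\Z^3$, the ball $B(\zeta,10b)$ either misses $g(U)$, or is the image of a ball compactly contained in $U$ on which $\nabla g$ is a constant positive multiple of $I$. These finitely many balls in $U$ are called \emph{cores}. By Lemma~\ref{lem:regular}, a core is the full preimage of its image.

\begin{lemma}\label{lem:prepare}
Let $y\in\Acal(V)$, let $U\cc V$ be open with $\abs{\partial U}=0$, and let $\delta>0$. There are $y'\in\Acal(V)$ with $\norm{\nabla y'-\nabla y}_{L^p}<\delta$, a number $\lambda\in(0,\delta)$ and a prepared map $g\in\Acal(U)$ such that
\[ \abs{\lambda g-y}\le3\delta,\qquad \lambda\abs{\nabla g}\le C\abs{\nabla y'}\quad\text{a.e.\ in }U. \]
\end{lemma}

\begin{proof}
Fix $R>\sup\abs y+2\delta$. Take $y'$ and $G$ from Lemma~\ref{lem:affine}(ii) with a very small $\eps$. The compact set $E=y'(\overline U\setminus G)$ has measure at most $\int_{U\setminus G}\abs{\nabla y'}^3$, so Lemma~\ref{lem:lattice} applies. The boundary of $y'(G)$ lies in $E$. Hence each ball $B(\zeta,c_1\lambda)$, $\zeta\in\lambda\Z^3$, either misses $\pi(y'(U))$, or is the image of an ellipsoid in $G$ on which $\pi\circ y'$ is affine. By Lemma~\ref{lem:regular}, this ellipsoid is its full preimage. On each ellipsoid, replace the affine map with a rescaled copy of the map from Lemma~\ref{lem:straight}, applied to its gradient normalized to norm one. This amounts to composing with a diffeomorphism supported in $\overline B(\zeta,c_1\lambda)$, and it increases the norm of the gradient at most by a factor $C$. Dividing the result by $\lambda$, we obtain $g$.
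\end{proof}

\subsection{Three families of thick surfaces}\label{ssec:walls}

A \emph{collar} of a hypersurface $\Sigma$ is a smooth function $s$ without critical points from an open neighborhood of $\Sigma$ to $(-1,1)$, such that $\Sigma=\{s=0\}$ and the sets $\{\abs s\le\theta\}$, $\theta<1$, are closed in the ambient space. We use the same word for the neighborhood, and in estimates we put $\nabla s=0$ outside it. A collar is \emph{halved} by passing to $2s$ on $\{\abs s<\frac12\}$.

Let $X$ be a finite union of closed cubes of a grid. A two-sided surface in $X$, with boundary in $\partial X$, is \emph{simple} if it is transversal to all cells and meets each face in arcs and each cube in discs. Its \emph{pattern} consists of the number of intersection points on each edge and of their pairing by the arcs in each face. We write $n_Q$ for the number of intersection points on the edges of a cell $Q$.

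Two simple surfaces with the same pattern differ by a diffeomorphism which is supported near $X$ and preserves every cell of the grid. This is the usual normal isotopy: one first slides the points along the edges, then moves the arcs inside the faces, and finally moves the discs inside the cubes, using that a system of disjoint discs in a ball is determined up to isotopy by its boundary, by (T2).

\begin{lemma}\label{lem:model}
Let $J\cc(0,1)$ be an open interval. On the unit grid, the pattern of any simple surface is realized by a simple surface with a collar $s$ such that
\[ \abs{\nabla s}\le C(J)\,n_Q\ \text{ on each cube }Q,\qquad \partial_is=0\ \text{ where }x_i\notin J+\Z . \]
On a given union of cubes where the pattern is that of parallel planes $\{x_m=\mathrm{const}\}$, we can take $s$ to be locally an affine function of $x_m$.
\end{lemma}

\begin{proof}
Choose closed intervals $J_1\subset J_2\subset J_3\subset J$, each in the interior of the next. Call a collar on a union of cells \emph{$J_k$-adapted} if it is invariant under moving a coordinate within a component of $\R\setminus(J_k+\Z)$. We construct a $J_k$-adapted collar on the $k$-skeleton for $k=1,2,3$.

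On each edge, we space the prescribed number of points equally in $J_1$. We give them disjoint affine collars of width comparable to the spacing, with signs determined by a coorientation of the given surface.

Let $k\in\{2,3\}$. On the $k$-cells of the region of parallel planes, extend the halved collar as a function of $x_m$. Let $Q=[0,1]^k$ be any other $k$-cell. The pattern divides the zero set in $\partial Q$ into at most $n_Q$ spheres $\gamma$ of dimension $k-2$, that is, pairs of points or circles. Let $E_\gamma\subset\partial Q$ be the side of $\gamma$ which does not contain the vertex $0$. Any two of these sets are nested or disjoint. Smooth the indicator function of $E_\gamma$ by a fixed monotone function of $s$, so that it equals $(1\pm s)/2$ for $\abs s\le\frac12$ and is unchanged for $\abs s\ge\frac34$. Let $u$ be the sum of these functions. Then $\{\abs s<\frac12\}=\{\dist(u,\Z+\frac12)<\frac14\}$.

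Since the collar is $J_{k-1}$-adapted, $u$ extends smoothly to $Q\setminus J_{k-1}^k$ by moving any coordinate outside $J_{k-1}$ to the endpoint of $[0,1]$ on its side. We have $\abs u+\abs{\nabla u}\le C(J)n_Q$. Let $\psi\ge0$ be smooth and convex, vanishing exactly on $J_{k-1}$, and put $\Psi(x)=\sum_i\psi(x_i)$. The gradient lines of $\Psi$ run from $J_{k-1}^k$ to $\partial Q$, and $u$ is constant along them. Choose a smooth function $\chi$ of $\Psi$ which is $0$ near $J_{k-1}^k$, equals $1$ outside $J_k^k$, and has positive derivative where $0<\chi<1$. For integers $j\ge1$, define
\[ s=\pm4\big(\chi u-j+\tfrac12\big)\quad\text{on}\quad\big\{\abs{\chi u-j+\tfrac12}<\tfrac14\big\}. \]
With the appropriate sign on each component, this extends the halved collar of $\partial Q$. It has no critical points, because $\chi u$ has positive derivative along the gradient lines where $\chi<1$. It is $J_k$-adapted and satisfies the gradient bound. Finally, the components of $\{u>j-\frac12\}$ in $\partial Q$ are the sets $E_\gamma$ of nesting depth $j$. So each component of $\{s=0\}$ consists of a graph over some $E_\gamma$ and a cylinder over $\gamma$, and is thus an arc or a disc spanning $\gamma$.
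\end{proof}

We denote points of the target by $z$. For positive integers $N,R$ and $\xi\in(0,1)$, consider the levels
\[ t_n=k+b\,\frac{j+\xi}N,\qquad n=kN+j,\quad \abs k\le R,\quad 0\le j<N . \]
A \emph{wall system} consists, for each $m\in\{1,2,3\}$, of disjoint, smoothly and properly embedded planes $\Sigma_{m,n}\subset\R^3$ and a collar $s_m$ of their union, such that:
\begin{itemize}
\item[(W1)] Outside a compact set, $\Sigma_{m,n}=\{z_m=t_n\}$, and $s_m$ is locally an increasing affine function of $z_m$.
\item[(W2)] Wherever two or three collars overlap, their gradients are linearly independent.
\end{itemize}
By Ehresmann's theorem, each component of a collar, or of an overlap of collars, is a trivial fiber bundle over the interval, square or cube in which the functions $s_m$ take their values.

\begin{lemma}\label{lem:walls}
Let $\Omega\cc U$, let $g\in\Acal(U)$ be prepared, $0\le\varphi\in C_c(\R^3)$ and $\eps>0$. There are a smooth embedding $h_0$ of $U$ with $\abs{h_0-g}\le b$, and a wall system with $R>\sup\abs g+3$, such that
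\begin{equation}\label{eq:wallenergy}
 \sum_{m}\int_\Omega\varphi\,\abs{\nabla(s_m\circ h_0)}^p\le CN^p\Big(\int_U\varphi\abs{\nabla g}^p+\eps\Big)
\end{equation}
and the following hold.
\begin{itemize}
\item[(W3)] There is a homeomorphism from $\{z_m=t_n\}$ onto $\Sigma_{m,n}$ which moves points by at most $b/10$.
\item[(W4)] For each $\zeta\in\Z^3$, the set $\Sigma_{m,n}\cap B(\zeta,7b)$ is empty or a single flat disc $\{z_m=\mathrm{const}\}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The mesh.}
Fix a compact neighborhood in $U$ of $\overline\Omega$ and of the closed cores. Let $X$ be the union of the cubes contained in it, from a translate of the grid of mesh size $\tau$. We take $\tau$ so small that the image under $g$ of each cube meeting $X$ has diameter less than $b/400$. By Fubini's theorem, we can choose the translate such that $g$ is absolutely continuous on each edge $e$ of $X$, almost every point of $e$ is regular or has $\nabla g=0$, and
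\begin{equation}\label{eq:mesh}
 \sum_{Q\subset X}\big(\max_Q\varphi\big)\,\tau^2\sum_{e\subset Q}\int_e\abs{\nabla g}^p\le C\Big(\int_U\varphi\abs{\nabla g}^p+\eps\Big).
\end{equation}
Here, we used the uniform continuity of $\varphi$ and decreased $\tau$ if necessary.

\emph{The levels.}
The function $t\mapsto\#\{x\in e\mid g_m(x)=t\}$ has integral at most $\int_e\abs{\nabla g}$. For almost every $t$, the points counted are finitely many regular interior points of $e$ at which $g_m$ has nonzero derivative along $e$. Let $\nu_m(e)$ be the total number of these points for the levels $t_n$. The Riemann sums of an integrable function with offset $\xi$ converge to its integral in $L^1(d\xi)$. Hence we can choose $N$ large and $\xi$ such that all levels have the property just stated and
\begin{equation}\label{eq:count}
 \frac{\nu_m(e)}N\le\frac1b\int_e\abs{\nabla g}+\eps'\quad\text{for all $m$ and $e$},
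\end{equation}
where $\eps'>0$ is as small as we like. We call the points counted \emph{crossings}.

\emph{The embedding.}
Shrink the cores slightly so that no crossing lies on their boundaries. Flatten $g$ on a tiny ball $\overline B(x,r)$ around each crossing $x$ outside the cores, using its Taylor polynomial $A$ at $x$ and $\eta=\gamma r$. If a plane $\{z_m=t_n\}$ passes through $g(x)$, its preimage under $A$ is transversal to the edge. For small $\gamma$ and $r$, the bound in Lemma~\ref{lem:cutoff}(i) therefore shows that no new crossings appear.

Lemma~\ref{lem:affine}(i) now gives a smooth embedding $h_0$ with $\abs{h_0-g}<b/400$ which has exactly the same crossings, all transversal, and which is a homothety over each ball $B(\zeta,9b)$ that belongs to a core. After a small translation of $h_0$, the planes are also transversal to the images of the faces, by Sard's theorem. In the rest of the proof, we identify $U$ with $h_0(U)$. So this set carries both the coordinates $x$, in which the grid is straight, and the coordinates $z$, in which the planes are flat. The cubes have $z$-diameter less than $b/100$.

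\emph{Simplifying the planes.}
Fix $m$. In each cube $Q$ of $X$, choose a slightly smaller smooth ball $Q^-$ such that the planes $\{z_m=t_n\}$ meet the shell between $\partial Q^-$ and $\partial Q$ in annuli joining its two boundary spheres. Remove the interiors of all balls $Q^-$ from a plane and keep only the unbounded component of the remainder. This is a plane with finitely many holes. Cap the holes, for all $n$ at once, by disjoint discs in the respective balls $Q^-$. We obtain disjoint embedded planes, and no intersection with an edge is added. Each hole lies in the convex hull of the cube containing its cap, so the new planes are parametrized by the old ones with displacement less than $b/100$.

Let $X'$ be the union of the cubes lying in the interior of $X$. The new planes meet all cubes of $X$ in discs. They meet no face of $X'$ in a circle, since the two adjacent discs would form a sphere. So they form a simple surface in $X'$. Its pattern is unchanged in the cubes contained in a ball $B(\zeta,8b)$. Indeed, the grid cuts a plane there in a connected graph which is too large to lie in a hole.

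\emph{Thickening.}
Fix four disjoint open intervals $I_0,\dots,I_3\cc(0,1)$, once and for all. We read the condition $x_i\in I_m$ in grid units and modulo one. By a normal isotopy, move the $m$-th family to the position given by Lemma~\ref{lem:model} on $X'$, with $J=I_m$ and with flat planes in the cubes contained in the balls $B(\zeta,8b)$. Its collar $s_m$ satisfies
\begin{equation}\label{eq:gradient}
 \abs{\nabla_xs_m}\le\frac C\tau\sum_{e\subset Q}\nu_m(e)\ \text{ on }Q,\qquad \partial_{x_i}s_m=0\ \text{ unless }x_i\in I_m .
\end{equation}
At each point, the nonzero entries of $\nabla_xs_1$, $\nabla_xs_2$ and $\nabla_xs_3$ thus occupy disjoint sets of positions. This proves (W2) on $X'$.

It remains to extend the collars. After a small perturbation, compactly supported in $U\setminus X'$, the three families are in general position everywhere. If $\tau$ is small, many layers of cubes separate $\partial X'$ from $\overline\Omega$ and the cores. Keeping $s_m$ except in the outermost layer, extend it to a defining function on some neighborhood of the whole family, equal to $z_m-t_n$ away from $U$. Let $\rho>0$ be a smooth function which equals $1$ near $\overline\Omega$ and the cores, equals a constant $\rho_0$ in the three outermost layers and outside $X'$, and satisfies $\partial_{x_i}\rho=0$ unless $x_i\in I_0$. Such a function is obtained from values at the vertices by multilinear interpolation with a smooth step in $I_0$. Replace $s_m$ by $s_m/\rho$ on $\{\abs{s_m}<\rho\}$. Where $\rho$ varies, its gradient only affects entries not used by any $\nabla_xs_m$, so linear independence persists. Elsewhere outside $\{\rho=1\}$, it follows from general position if $\rho_0$ is small.

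This is a wall system with (W3) and (W4), since nothing has changed in the balls $B(\zeta,7b)$ which do not belong to a core. Finally, \eqref{eq:wallenergy} follows from \eqref{eq:gradient}, \eqref{eq:count}, H\"older's inequality and \eqref{eq:mesh}.
\end{proof}

\subsection{Removing double circles}\label{ssec:switch}

A wall system is \emph{standard} if any two planes from different families meet in a single properly embedded line, and any three planes from different families meet in a single point.

\begin{lemma}\label{lem:switch}
For a wall system satisfying \textup{(W3)} and \textup{(W4)}, there is a standard wall system $\Sigma^*_{m,n}$, $s_m^*$ such that $\Sigma^*_{m,kN+j}\subset\{\abs{z_m-k}<3b\}$ and
\begin{equation}\label{eq:switch}
 \sum_m\abs{\nabla s_m^*(z)\cdot v}\le C\sum_m\abs{\nabla s_m(z)\cdot v}\quad\text{for all }z,v\in\R^3 .
\end{equation}
\end{lemma}

\begin{proof}
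By (W3), three planes from different families can only meet in one ball $B(\zeta,7b)$, and by (W4) they meet there exactly once. Two planes, say from the first two families, can only meet in a column $\abs{z_1-k_1},\abs{z_2-k_2}<2b$. Where $\dist(z_3,\Z)\le3b$, this column lies in the balls of (W4), and the intersection is a straight segment in each of them. So the intersection consists of one line and finitely many circles, each of which lies between two consecutive segments.

Transport such a circle to the flat plane by (W3), fill it, and transport it back. This shows that the disc which it bounds in either plane lies in a \emph{beam}
\[ \big\{\abs{z_1-k_1}<\tfrac52b,\ \ \abs{z_2-k_2}<\tfrac52b,\ \ k_3+\tfrac52b<z_3<k_3+1-\tfrac52b\big\}. \]
The beams of all three directions are pairwise disjoint, and each meets only two families. The discs contain no points of the double lines, because these lines are unbounded and do not cross the circles. Call the complement of all these discs in a plane its \emph{outer part}. It is connected and unbounded, and it contains all double lines of that plane.

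We remove the double circles one at a time. At intermediate stages, the planes are only immersed, and we regard them as one immersion of a disjoint union of planes. A double circle has two preimages, which bound discs $D_1$ and $D_2$. Near the circle, the image is the product of the circle with a cross, whose arms are the inner and outer sides of $\partial D_1$ and $\partial D_2$. Replace the cross by two disjoint arcs, joining the outer side of $\partial D_1$ to the inner side of $\partial D_2$, and the outer side of $\partial D_2$ to the inner side of $\partial D_1$. If the discs are disjoint, this exchanges them. If $D_2\subset D_1$, it replaces $D_1$ by $D_2$ and closes up $D_1\setminus D_2$ to a compact surface, which we discard.

In both cases, we again have immersed planes, with fewer double circles. The outer parts are kept, apart from the rounding at their boundaries, and each of their holes is filled by pieces from the same beam. A disc bounded by a remaining double circle again misses the outer parts, since these are connected and unbounded. So we can continue. In the end, only the original double lines remain. The resulting planes $\Sigma^*_{m,n}$ are thus embedded, disjoint within each family, and have the required intersections and location.

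To obtain collars, we perform each replacement in a fixed model. The component of the overlap containing the circle is a circle bundle over the square of values of, say, $(s_1,s_2)$. We use the preimages of two smooth arcs in this square which follow the axes outside $[-\frac12,\frac12]^2$ and round off two opposite corners of the cross. Up to reflection, the same arcs are used every time. For an absolute constant $c>0$, their $c$-neighborhoods are disjoint, and the signed distance to the arcs is smooth there. In the overlap, let $s^*$ be this signed distance, evaluated at $(s_1,s_2)$ and divided by $c$. Along all other retained pieces, let $s^*=\pm s_m/c$, where $m$ is the family from which the piece originates. With signs given by the coorientation of the new planes, these definitions match. The new collars overlap only along the double lines, where they are multiples of the old ones. Hence (W1), (W2) and \eqref{eq:switch} hold.
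\end{proof}

\begin{lemma}\label{lem:assemble}
For a standard wall system, let $P$ be the compact region between the outermost planes of the three families. There is a smooth embedding $H$ of $P$ such that for all $m$ and $n$, the set $\{\abs{H_m-n}\le\frac18\}$ is the part in $P$ of the component of $\{\abs{s_m}\le\frac12\}$ containing $\Sigma_{m,n}$, and $H_m=n+s_m/4$ on it.
\end{lemma}

\begin{proof}
Each plane separates $\R^3$, and the planes of a family are ordered as they are at infinity. A double line crosses each plane of the third family once, hence in this order. In each plane, the double lines therefore form a grid with quadrilateral cells. Six such quadrilaterals form a sphere, as for the planes $\{z_m=n\}$.

We prescribe $H_m=n+s_m/4$ on the collar of $\Sigma_{m,n}$ and define the missing components in four steps, shrinking the collars slightly in each step. On triple overlaps, nothing is missing. A double overlap is a bundle of intervals over a square. The third component is prescribed on the triple overlaps, where it increases along the fibers, and we extend it with positive derivative along the fibers.

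Next, consider a quadrilateral in $\Sigma_{m,n}$. The two components other than $H_m$ are given near its boundary. They extend to a diffeomorphism onto the corresponding square, by the smooth Schoenflies theorem in the plane. We transport this extension through the collar by a vector field $Y$ with $Y\cdot\nabla s_m=1$ which annihilates these two components on the overlaps. Such a field exists by a partition of unity.

Now $H$ is a diffeomorphism from a neighborhood of the planes in $P$ onto a neighborhood of the planes $\{z_m=n\}$ in a box. In each cube of this box, take a smooth sphere in that neighborhood which encloses the remaining part of the cube and misses the slabs $\{\abs{z_m-n}\le\frac18\}$. Its preimage bounds a ball by (T2). This ball misses the union of the planes, which is connected and unbounded. Again by (T2), $H$ extends over all these balls.
\end{proof}

\subsection{Weak and strong approximation}\label{ssec:proofs}

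\begin{proof}[Proof of Proposition~\ref{prop:bound}]
Choose a smooth domain $U$ with $\Omega\cc U\cc V$, and take $y'$, $\lambda$ and $g$ from Lemma~\ref{lem:prepare} with a small $\delta$. Apply Lemma~\ref{lem:walls} with $\delta\lambda^{-p}$ in place of $\eps$, and then Lemmas~\ref{lem:switch} and~\ref{lem:assemble}. By the choice of $R$, we have $h_0(U)\subset P$. The location of the planes $\Sigma^*_{m,n}$ gives $\abs{H_m(z)/N-z_m}\le3$.

Let $\kappa:\R\to\R$ be a fixed smooth nondecreasing function with $\kappa(0)=0$ and $\kappa(t+1)=\kappa(t)+1$, whose derivative is supported in $\Z+[-\frac18,\frac18]$. For $0<\sigma<1$, the function $\kappa_\sigma=(1-\sigma)\kappa+\sigma\id$ is a diffeomorphism of $\R$. Hence
\[ h^\sigma=\frac\lambda N\big(\kappa_\sigma\circ H_m\circ h_0\big)_{m=1,2,3} \]
is a smooth embedding of $U$, and $\abs{h^\sigma-y}\le C\delta$. As $\sigma\to0$, it converges in $C^1(\overline\Omega)$ to the map defined with $\kappa$. The gradient of $\kappa\circ H_m$ vanishes except where $H_m=n+s_m^*/4$. By \eqref{eq:switch} and \eqref{eq:wallenergy}, we conclude that
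\[ \lim_{\sigma\to0}\int_\Omega\varphi\abs{\nabla h^\sigma}^p\le C\frac{\lambda^p}{N^p}\sum_m\int_\Omega\varphi\,\abs{\nabla(s_m\circ h_0)}^p\le C\int_U\varphi\abs{\nabla y'}^p+C\delta . \]
It remains to choose first $\delta$ and then $\sigma$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Injective continuous maps which are bounded in $W^{1,3}$ are locally equicontinuous \cite[Chapter 2]{HK}. So each of (ii) and (iii) implies (i).

Assume (i). As in \cite{KroeRei}, we first shrink the domain. The flow of a smooth, compactly supported vector field pointing transversally into $\Omega$ gives diffeomorphisms $\Psi_j\to\id$ in $C^1(\R^3)$ with $\Psi_j(\overline\Omega)\subset\Omega$. Then $y\circ\Psi_j\to y$ in $W^{1,p}(\Omega)$, and $y\circ\Psi_j\in\Acal(V_j)$ for a neighborhood $V_j$ of $\overline\Omega$. Applying Proposition~\ref{prop:bound} to these maps, with $\varphi$ close to the indicator function of $\overline\Omega$ and equal to one on it, we obtain (ii).

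For (iii), we may likewise assume that $y\in\Acal(V)$ with $\Omega\cc V$. Given $\eps>0$, take $y'$ and $G=\bigcup_iG_i$ from Lemma~\ref{lem:affine}(ii) with $U=\Omega$, and let $A_i$ be the affine map which agrees with $y'$ on the ball $G_i$. Let $K_i\subset G_i$ be the concentric closed ball whose radius is smaller by $2\eta$, and let $S_i$ be the associated shell, so that $K_i\cup S_i=G_i$. Let $M\ge1$ bound all numbers $\abs{\nabla A_i}^p\abs{(\nabla A_i)^{-1}}^p$. For small $\eta$, there is a function $0\le\varphi\in C_c(V)$ with
\[ \varphi\ge1\ \text{ on }\overline\Omega\setminus G,\qquad \varphi\ge M\ \text{ on }\bigcup_iS_i,\qquad \int_V\varphi\abs{\nabla y'}^p<2\eps . \]
Proposition~\ref{prop:bound} gives a smooth embedding $h$ with $\int_\Omega\varphi\abs{\nabla h}^p\le C\eps$, so close to $y'$ that it can be flattened to $A_i$ on each $K_i$. The flattened map $h'$ agrees with $y'$ on $K=\bigcup_iK_i$, and Lemma~\ref{lem:cutoff}(ii) gives
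\[ \int_\Omega\abs{\nabla h'-\nabla y'}^p\le C\int_{\Omega\setminus K}\big(\abs{\nabla h'}^p+\abs{\nabla y'}^p\big)\le C\int_\Omega\varphi\big(\abs{\nabla h}^p+\abs{\nabla y'}^p\big)\le C\eps . \]
Moreover, $\abs{h'-y'}\le\eps$ if $\eta$ is small. By Lemma~\ref{lem:cutoff}(iii) and the discussion following it, $h'$ is a strong limit of injective maps in $W^{1,p}(\Omega)\cap C(\overline\Omega)$. As $\eps$ was arbitrary, (iii) follows.
\end{proof}

\subsection{Prescribed boundary values}\label{ssec:dirichlet}

A compact subset of $\R^3$ is \emph{cellular} if it is the intersection of a sequence of closed topological $3$-balls, each contained in the interior of the preceding one. By a theorem of Armentrout \cite{Arm}, a continuous map of the $3$-sphere onto itself with cellular fibers is a uniform limit of homeomorphisms.

\begin{theorem}\label{thm:dirichlet}
Let $y_0$ be an orientation preserving smooth diffeomorphism of $\R^3$. Suppose that $y\in W^{1,p}(\Omega;\R^3)$ has finite distortion and trace $y_0$ on $\partial\Omega$, and extend it by $y_0$ to $\R^3$. Then $y$ is a strong $W^{1,p}(\Omega)$-limit of Sobolev homeomorphisms $\overline\Omega\to y_0(\overline\Omega)$ with boundary values $y_0$ if and only if $y^{-1}(z)$ is cellular for every $z\in\R^3$.
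\end{theorem}

\begin{proof}
Composing with $y_0^{-1}$, we may assume that $y_0=\id$. If homeomorphisms $h_j$ as in the statement converge to $y$, their extensions converge uniformly, by equicontinuity. Pass to a subsequence with $\abs{h_j-y}\le2^{-j}/8$. Then the balls $h_j^{-1}(\overline B(z,2^{-j}))$ show that $y^{-1}(z)$ is cellular.

Conversely, if the fibers are cellular, Armentrout's theorem gives $y\in\Acal(V)$ for a large ball $V$. With $\Psi_j$ as above, we have $\Psi_j\circ y\circ\Psi_j^{-1}\to y$ in $W^{1,p}$. So we may assume that $y=\id$ outside a compact subset of a smooth domain $\Omega_0\cc\Omega$. Repeat the last part of the proof of Theorem~\ref{thm:main}, with $U=\Omega_0$ in Lemma~\ref{lem:affine}(ii). In addition to the balls $K_i$, use $K_0=\R^3\setminus\Omega_0$ with $A_0=\id$, which is allowed in Lemma~\ref{lem:cutoff}. The estimates are unchanged. The approximating maps are locally injective on $\R^3$ and equal to the identity on $K_0$. Being proper local homeomorphisms of $\R^3$, they are homeomorphisms.
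\end{proof}

\subsection{Vanishing self-repulsion and further remarks}\label{ssec:remarks}

For the following application, we use the result of \cite{OAI} that for $2<p<\infty$, every $W^{1,p}$-homeomorphism between bounded domains in $\R^3$ is a strong $W^{1,p}$-limit of smooth diffeomorphisms. Combined with domain shrinking, it shows that the maps in Theorem~\ref{thm:main}(iii) can be taken to be smooth embeddings of $\overline\Omega$.

\begin{corollary}\label{cor:gamma}
Let $p>3$, and let $W:\R^{3\times3}\to[0,\infty)$ be quasiconvex with $W(F)\le C_W(1+\abs F^p)$. Suppose that $\Dcal:W^{1,p}_+(\Omega;\R^3)\to[0,\infty]$ is finite on smooth embeddings of $\overline\Omega$ and infinite on maps which are not injective in $\Omega$. Then, as $\eps\searrow0$, the functionals $\int_\Omega W(\nabla y)+\eps\Dcal(y)$ $\Gamma$-converge on $W^{1,p}_+$, with respect to weak convergence in $W^{1,p}$, to
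\[ E_0(y)=\begin{cases}\int_\Omega W(\nabla y)&\text{if $y$ is approximately injective},\\ +\infty&\text{else}.\end{cases} \]
\end{corollary}

\begin{proof}
\emph{Lower bound:} A weak limit of maps with finite $\Dcal$ is a uniform limit of injective maps, and the integral is weakly lower semicontinuous.

\emph{Recovery sequence:} If $E_0(y)<\infty$, take smooth embeddings $h_j\to y$ in $W^{1,p}$. They preserve orientation for large $j$, and their integrals converge. Given $\eps_k\to0$, let $j(k)\to\infty$ so slowly that $\eps_k\Dcal(h_{j(k)})\to0$.
\end{proof}

\begin{remark}[An admissible repulsion term]
The corollary applies to the following variant, without Jacobian weights, of the term in \cite{KroeRei}:
\[ \Dcal(y)=\iint_{\Omega\times\Omega}\frac{\abs{x-\tilde x}^q}{\abs{y(x)-y(\tilde x)}^q}\,dx\,d\tilde x,\qquad q\ge\frac{6p}{p-3}. \]
Indeed, as $y$ is H\"older continuous with exponent $1-3/p$, the integral diverges near any pair of distinct points with the same image.
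\end{remark}

\begin{remark}[Sets of small measure]
The proof of Lemma~\ref{lem:lattice} works in every dimension. Its first half is closely related to Laczkovich's question whether every set of positive measure has a Lipschitz image containing a ball, which Preiss answered in the plane by a different method, see \cite{ACP}. We make no claim of priority for this use of the Monge--Amp\`ere equation.
\end{remark}

\begin{remark}[What is not covered]\label{rem:limits}
Our approximations strongly compress certain regions. We therefore do not obtain convergence of singular terms such as $\int_\Omega(\det\nabla y)^{-r}$, and Corollary~\ref{cor:gamma} does not include the energy of \cite{KroeRei}. The restriction to three dimensions enters through \textup{(T1)}, \textup{(T2)} and the surgery of surfaces.
\end{remark}

\end{document}
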